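\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bW}{\mathbf W}
\newcommand{\tG}{\widetilde G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irrep}{Irrep}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\sgn}{sgn}

\title{Shintani descent and almost characters of arbitrary algebraic groups}
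\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G$ be any algebraic group over a finite field. We prove that the $m$-th Shintani basis of $G$ is periodic in $m$ up to roots of unity. Almost characters are therefore always defined, and we show that they are eigenvectors of the twisting operator, as conjectured by Deshpande. We attach to $G$ a set of simple perverse sheaves, and to each Frobenius-stable one a virtual complex with that leading term. The trace of Frobenius functions of these complexes are the almost characters. For connected reductive groups the complexes are Lusztig's character sheaves. Hence their characteristic functions are the almost characters defined by Shintani descent, with no restriction on the centre or on the field.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $q$ be a power of a prime $p$ and let $\mathtt k=\overline{\mathbb F}_q$. We fix a prime $\ell\ne p$ and an isomorphism $\Ql\cong\mathbb C$, to which absolute values and weights refer. Let $G$ be an algebraic group over $\mathtt k$, not assumed connected or affine, with an $\mathbb F_q$-Frobenius $F$.

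\subsection{Shintani descent and almost characters}
Following Deshpande \cite{De1}, let $\Irrep(G,F)$ be the set of irreducible representations of all pure inner forms of $G^F$. Let $\Fun([G],F)$ be the space of class functions on these forms. For $m\ge1$ there is a Shintani descent map
\[
\Sh_m:\Irrep(G,F^m)^F\hookrightarrow\Fun([G],F),
\]
defined up to roots of unity. Its image is an orthonormal basis, the $m$-th Shintani basis. The space $\Fun([G],F)$ also carries a twisting operator $\Theta$. The definitions are recalled in \S\ref{s:prel}.

For $GL_n$ the theory is due to Shintani \cite{Shi}. Shoji \cite{S1} showed, for connected groups satisfying additional conditions, that the Shintani basis stabilizes for sufficiently divisible $m$ and then consists of eigenvectors of $\Theta$. The stable vectors are called almost characters. Deshpande proved these statements when $G^\circ$ is unipotent \cite{De1}, and identified the almost characters with the trace functions of character sheaves. He later did the same when $G^\circ$ is solvable, and obtained periodicity in $m$ \cite[Thm.~1.4]{De2}. Both papers conjecture that the results hold for every algebraic group; see \cite[Conj.~1.5]{De2}.

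For connected reductive groups, the comparison of almost characters with character sheaves is a conjecture of Lusztig. Shoji proved it for connected centre \cite{S2}. For disconnected centre, versions of it are known for special linear and unitary groups \cite{S3,Bon} and for symplectic and orthogonal groups \cite{Wa}, under restrictions on $p$ or $q$. See \cite{DM2,Ge} for the state of related questions.

\subsection{Main results}
\begin{thm}\label{t:A}
Let $G$ be any algebraic group with a Frobenius $F$.\\
(i) There is a positive integer $m_0$ such that, up to scaling by roots of unity, the $m$-th Shintani basis depends only on $m$ modulo $m_0$. For $m$ divisible by $m_0$, we call its elements and their multiples by roots of unity the almost characters of $(G,F)$.\\
(ii) Every almost character is an eigenvector of $\Theta$.
\end{thm}

Let $K(G,F)$ be the Grothendieck group of mixed, conjugation equivariant, perverse Weil sheaves on $G$. A class $C\in K(G,F)$ has a trace function $T^n_C\in\Fun([G],F^n)$ for each $n\ge1$. We call $C$ a \emph{Shintani class} if $T_C^n$ is an almost character of $(G,F^n)$ for every $n$.

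\begin{thm}\label{t:B}
Let $G$ be any algebraic group. There is a set $CS(G)$ of isomorphism classes of simple equivariant perverse sheaves on $G$, depending only on $G$, such that the following holds for every Frobenius $F$.\\
(i) Each $P\in CS(G)^F$ has a Weil structure of weight $\dim G$ for which there is a Shintani class
\[
C_P=[P]+(\text{an integral combination of simple perverse sheaves of lower weight}).
\]
The class $C_P$ is unique up to twisting the Weil structure by a root of unity.\\
(ii) The map $P\mapsto T^1_{C_P}$ is a bijection from $CS(G)^F$ onto the set of almost characters of $(G,F)$ modulo roots of unity.
\end{thm}

\begin{thm}\label{t:C}
If $G$ is connected reductive, then $CS(G)$ is the set of Lusztig's character sheaves and $C_P=[P]$. Thus, for all $p$ and $q$, the characteristic functions of the $F$-stable character sheaves are, up to scalars, the almost characters.
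\end{thm}

\begin{rk}
The lower terms cannot be omitted in general. For $\mathbb G_a\rtimes\mathbb G_m$, the character of degree $q-1$ is an almost character, and its class is $[\delta_1(-1)]+[\Ql{}_{,\mathbb G_a}[1]]$.

Every class is represented by a Weil complex. However, for general $G$ we do not single out a representative of $C_P$ with scalar endomorphisms, and we do not construct the modular categories predicted in \cite[Conj.~1.5]{De2}. In Theorem \ref{t:C} the almost characters are those defined by Shintani descent. We do not identify their expansions with Lusztig's explicit Fourier matrices.
\end{rk}

In \S\ref{s:prel} we set up notation, using the commuting pairs and convolutions of \cite{De1}. In \S\ref{s:per} we prove Theorem \ref{t:A}. Galois theory shows that there are only finitely many Shintani bases, and the trace formula shows that they recur periodically. No structure theory is needed here.

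In \S\ref{s:prod} we show that convolution products of almost characters come from virtual complexes. To pass from a product to a single factor we need the values of almost characters at the identity, which we study in \S\ref{s:one}. There we use the Clifford theory of Boyarchenko and Drinfeld \cite{Bo,BD}, as does \cite{De2}. We also use the relation between Shintani descent, Deligne--Lusztig varieties and Hecke algebras found by Asai and by Digne and Michel \cite{As,DM1}. In \S\ref{s:end} we deduce Theorems \ref{t:B} and \ref{t:C}.

\section{Preliminary constructions}\label{s:prel}

\subsection{Commuting pairs}
We work with perfect schemes, so that $F$ is an automorphism. Put $\tG=G\rtimes\la F\ra$, $\pi_0=G/G^\circ$ and $\Pi=\tG/G^\circ$. The elements of $GF^m$ are said to have degree $m$. If $\deg y\ne0$, the centralizer $G^y$ is finite, and by Lang's theorem $G^\circ y$ is a single $G^\circ$-conjugacy class. If $\deg y=n>0$, then $y^{m/n}=F^m$ for all sufficiently divisible $m$.

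For $(m,n)\ne(0,0)$ let $\cF_{m,n}$ be the space of $G$-invariant functions on commuting pairs $(x,y)\in GF^m\times GF^n$. Its inner product is
\[
\la\varphi,\varphi'\ra=\sum_{(x,y)\text{ mod }G}\frac{\varphi(x,y)\overline{\varphi'(x,y)}}{|G^x\cap G^y|}.
\]
Thus $\cF_{0,n}=\Fun([G],F^n)$, and $\Theta\varphi(g,y)=\varphi(g,gy)$. For $n>0$ we have a convolution $\cF_{m,n}\times\cF_{m',n}\to\cF_{m+m',n}$ and a duality $\cF_{m,n}\to\cF_{-m,n}$:
\[
(\varphi*\varphi')(x,y)=\sum_{x_1x_2=x}\varphi(x_1,y)\varphi'(x_2,y),\qquad \varphi^\vee(x,y)=\overline{\varphi(x^{-1},y)}.
\]
In the sum, $x_1$ and $x_2$ commute with $y$. The isometries $s:\cF_{kn,n}\to\cF_{0,n}$ given by $s\varphi(g,y)=\varphi(gy^k,y)$ respect both operations.

\subsection{Twisted characters}
For $m\ne0$ let $\cI_m=\Irrep(G,F^m)$. This is the set of $G$-conjugacy classes of pairs $(x,W)$, where $\deg x=m$ and $W$ is an irreducible representation of $G^x$. We denote such a pair by $W$, and we put $W^\vee=(x^{-1},W^*)$ and $f_W=|G^x|/\dim W$. Let $\cI_m^d$ be the subset fixed by $F^d$. Note that $F^m$ fixes all of $\cI_m$.

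An \emph{$F^d$-structure} on $W\in\cI_m^d$ is an extension of $W$ to the centralizer of $x$ in $G\rtimes\la F^d\ra$. Any two differ by rescaling the action of the elements of degree $d$. A structure is \emph{finite} if its image is finite. It is \emph{unitary} if it is a finite structure rescaled by a cyclotomic number of absolute value $1$. All structures below are unitary. The \emph{canonical} $F^m$-structure is the one in which $x$ acts trivially.

For $d\mid n$ define $T_W^n\in\cF_{m,n}$ and $\chi_W^n\in\cF_{n,m}$ by
\[
T_W^n(x,y)=\chi^n_W(y,x)=\tr(y^{-1},W),
\]
extended by conjugation, and by zero away from the class of $x$. The $T_W^n$ with $W\in\cI_m^n$ form an orthonormal basis of $\cF_{m,n}$ \cite[\S2]{De1}. Shintani descent is $\Sh_m(W)=s(T^1_W)$, computed with a finite structure.

For $V\in\cI_n^m$ and $W\in\cI_m^n$ put $S(V,W)=\la\chi_V^m,T_W^n\ra$. This is a unitary matrix, and $S(W,V)=\overline{S(V,W)}=S(V,W^\vee)$. We have
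\begin{equation}\label{e:exp}
\chi_V^m=\sum_WS(V,W)T_W^n,\qquad T_W^n=\sum_VS(W,V)\chi_V^m .
\end{equation}
If $n\mid m$ and $V$ has its canonical structure, then $s(\chi_V^m)=\chi_V^0$. So the $S(W,V)$ are then the coordinates of $s(T_W^n)$ in the basis $\{\chi^0_V\}_{V\in\cI_n}$. Schur orthogonality gives
\begin{equation}\label{e:schur}
\chi_V^m*\chi_{V'}^{m'}=\delta_{V,V'}\,f_V\,\chi_V^{m+m'},\qquad(\chi_V^m)^\vee=\chi_V^{-m}.
\end{equation}

\begin{lem}\label{l:arith}
For finite structures, $S(V,W)$ is cyclotomic, and $\sigma S(V,W)=S(\sigma V,\sigma W)$ for every Galois automorphism $\sigma$. In particular $|\sigma S(V,W)|\le1$. Moreover $f_VS(V,W)$ and $f_WS(V,W)$ are algebraic integers.
\end{lem}
\begin{proof}
Only the last statement needs proof. If $V=(y,V)$, the element $\sum_xT_W^n(x,y)\,x$ commutes with $G^y$ and acts on $V$ by the scalar $f_VS(W,V)$. It has algebraic integer coefficients and acts through a finite group, so this scalar is integral. The other case is symmetric.
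\end{proof}

\subsection{The sheaf-function correspondence}
A Weil complex for $F^d$ on $GF^m$ will mean a mixed complex equivariant under conjugation by $G\rtimes\la F^d\ra$. Real weights are allowed. For $n>0$ divisible by $d$ it has the trace function $T_K^n(x,y)=\tr(y^{-1},K_x)$; here $y^{-1}$ is a geometric Frobenius. We write $K\otimes\lambda$ for the twist of $K$ which multiplies the geometric Frobenius by $\lambda$.

Each $W\in\cI_m^d$ with a finite structure is such a complex, namely a local system on the class of $x$. Convolution with compact supports satisfies $T^n_{K*K'}=T_K^n*T_{K'}^n$ \cite[\S2]{De1}.

A \emph{Lefschetz function} is an integral combination of functions $n\mapsto\alpha^n$ with $\alpha\in\Ql^\times$. Let $K$ be a Weil complex for $F^d$ on $GF^m$ with $m\neq0$, and let $W\in\cI_m^d$ have a finite structure. Then
\begin{equation}\label{e:lef}
n\longmapsto\la T_K^n,T_W^n\ra\quad\text{is a Lefschetz function on }d\Z_{>0},
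\end{equation}
since it is the trace of Frobenius on $\Hom_{G^x}(W,K_x)$.

\begin{lem}\label{l:lead}
(i) Let $P,P'$ be equivariant perverse Weil sheaves on $G$, pure of weight $\dim G$. Then $\la T_P^n,T_{P'}^n\ra=\tr(F^n,\Hom(P,P'))+o(1)$, where $\Hom$ denotes geometric equivariant morphisms.\\
(ii) A class in $K(G,F)$ whose trace functions vanish for all large $n$ is zero.\\
(iii) If $\|T_C^n\|=1$ for all $n$, then $C=\pm[P]+(\text{terms of lower weight})$, where $P$ is geometrically simple of weight $\dim G$. We call $P$ the leading term of $C$.
\end{lem}
\begin{proof}
Part (i) is the usual approximate orthogonality \cite[\S\S1.7--1.8]{Ka}. We have $\overline{T^n_{P'}}=q^{n\dim G}T^n_{\mathbb DP'}$. The group $H_c^i(G,P\otimes\mathbb DP')$ has weights $\le i$ and vanishes for $i>0$. For $i=0$ it is dual to the space of nonequivariant morphisms from $P$ to $P'$. Now apply the trace formula, divide by $|G^{\circ y}|\sim q^{n\dim G}$, and average over the $y\in\Pi$ of degree $n$.

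Let $C\ne0$ have top weight $w$, and let $n_i$ be the multiplicities of its simple constituents of that weight. By (i), the Ces\`aro mean of $q^{n(\dim G-w)}\|T_C^n\|^2$ is $\sum n_i^2$. This proves (ii). In (iii) it gives $w=\dim G$ and $\sum n_i^2=1$. Then $\tr(F^n,\End P)\to1$, so $\End P=\Ql$. Since pure perverse sheaves are geometrically semisimple, $P$ is geometrically simple.
\end{proof}

\subsection{Exponential polynomials}
An \emph{exponential polynomial} is a $\Qb$-linear combination of Lefschetz functions, defined on an arithmetic progression of positive integers. Periodic functions with algebraic values are examples.

Fix a complement $\Lambda$ to the roots of unity in $\Ql^\times$. An exponential polynomial is uniquely a finite sum $\sum_{\gamma\in\Lambda}c_\gamma(n)\gamma^n$ with periodic $c_\gamma$. Its \emph{expansion at $n$} is $\sum c_\gamma(n)[\gamma]\in\Qb[\Lambda]$. This defines a ring homomorphism to an integral domain. The expansions of a Lefschetz function have algebraic integer coefficients.

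\begin{lem}\label{l:per}
(i) Suppose that a progression is covered by finitely many sets $Z_i$, each the common zero set of finitely many exponential polynomials. Then for some $N$, every residue class modulo $N$ in the progression lies in one of the $Z_i$.\\
(ii) If $u$ takes finitely many algebraic values, and $Eu=E'$ for exponential polynomials $E,E'$ with $E$ nowhere zero, then $u$ is periodic.
\end{lem}
\begin{proof}
Choose $N$ so that all the coefficients $c_\gamma$ involved are constant on classes modulo $N$. Suppose that a class lies in no $Z_i$. For each $i$ choose a defining function with nonzero expansion on that class. Their product has nonzero expansion but vanishes on the class, which is impossible. For (ii), apply (i) to the zero sets of the functions $cE-E'$.
\end{proof}

\section{Periodicity of Shintani descent}\label{s:per}
In this section we mostly write $n$ for the Shintani index. Put $r=\dim\cF_{0,1}$, so that $|\cI_n^1|=r$ for all $n\ge1$. The elements of $\cI_1$ are given their canonical structures. We repeatedly use Kronecker's observation that there are finitely many algebraic integers of bounded degree with bounded conjugates.

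\subsection{Finiteness}
\begin{lem}\label{l:fin}
The functions $\Sh_n(V)$, for all $n\ge1$ and $V\in\cI_n^1$, form a finite set modulo roots of unity.
\end{lem}
\begin{proof}
Let $v=\Sh_n(V)$. The Galois group of $\mathbb Q^{ab}$ permutes $\cI_n^1$. The stabilizer of $V$ thus has a fixed field $k_V$ of degree at most $r$, and it multiplies $v$ by roots of unity. The values of $v$ are algebraic integers. Their conjugates are bounded independently of $n$, because every conjugate of $v$ has norm $1$. For two values $z,z'$ we have $z\bar z'\in k_V$. Hence there are finitely many possibilities for the line of $v$.

Let $z$ be a nonzero value. Then $z^M\in k_V$ for some $M$, and $X^M-z^M$ has abelian Galois group over $k_V$. Schinzel's theorem \cite[Thm.~2]{Sc} says that if $X^M-c$ has abelian Galois group over a number field containing exactly $w$ roots of unity of order dividing $M$, then $c^w$ is an $M$-th power in that field. So $z^w$ is a root of unity times an integer of $k_V$, where $w$ is bounded in terms of $r$. This leaves finitely many possibilities for $z$ modulo roots of unity.
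\end{proof}

\subsection{Families}
For $W,W'\in\cI_1$ let $L_{W,W'}(n)$ be convolution with $T_W^n*(T_{W'}^n)^\vee$ on $\cF_{1,n}$. We identify $\cF_{1,n}$ with a fixed space using the basis $\{T_U^n\}_{U\in\cI_1}$. By \eqref{e:exp}, the coordinates of $\chi_V^1$ are then those of $\Sh_n(V)$. By \eqref{e:lef}, the matrix entries of $L_{W,W'}(n)$ are Lefschetz functions of $n$. By \eqref{e:schur}, $\chi_V^1$ is an eigenvector with eigenvalue
\begin{equation}\label{e:eig}
f_V^2\,S(W,V)\overline{S(W',V)}.
\end{equation}
Since $S$ is unitary, these operators span all operators that are diagonal in the basis $\{\chi_V^1\}$. So a given basis has the same lines as the $n$-th Shintani basis if and only if it diagonalizes every $L_{W,W'}(n)$. By Lemmas \ref{l:fin} and \ref{l:per}(i), there is an $N$ such that these lines depend only on $n$ modulo $N$.

\begin{defn}
A \emph{family} is a sequence $V_n\in\cI_n^1$, indexed by the positive integers in a class modulo $N$, with unitary $F$-structures such that $s(T^1_{V_n})$ is independent of $n$.
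\end{defn}

Up to a constant rescaling there are finitely many families, and every $V\in\cI_n^1$ belongs to one. By \eqref{e:eig}, $f_{V_n}^2$ is an exponential polynomial in $n$.

\begin{lem}\label{l:fam}
After enlarging $N$, each family has the following properties.\\
(i) $f_{V_n}=\varepsilon_nE(n)$, where $\varepsilon_n=\pm1$ and $E$ is an exponential polynomial whose expansion is independent of $n$.\\
(ii) For $m\ne0$ and $W\in\cI_m^d$ with a finite structure, $\varepsilon_n^{m-1}S(V_n,W)$ is a periodic function of the indices $n$ divisible by $d$.
\end{lem}
\begin{proof}
By duality we may assume that $m>0$. We have $\chi^1_{V_n}=\sum_{U\in\cI_1}v_UT_U^n$ with constant $v_U$. By \eqref{e:schur} and \eqref{e:lef},
\begin{equation}\label{e:pow}
f_{V_n}^{m-1}S(V_n,W)=\la(\chi^1_{V_n})^{*m},T_W^n\ra
\end{equation}
is an exponential polynomial.

Choose $U$ with $v_U\ne0$. The number $S(V_n,W)\overline{S(V_n,U)}{}^{\,m}$ does not depend on the unitary structure of $V_n$, so we may compute it with a finite one. By Lemma \ref{l:arith} its denominator and its conjugates are bounded. So is its degree, since it is fixed by every automorphism that fixes $V_n$ and the characters of the extended representations $W$ and $U$. Hence $S(V_n,W)$ takes finitely many values. Squaring \eqref{e:pow} and using Lemma \ref{l:per}(ii), we find that $S(V_n,W)^2$ is periodic.

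Take $m=2$. After enlarging $N$, there is a $W$ for which $S(V_n,W)^2$ is a constant $c^2\neq0$. Then $E(n)=f_{V_n}S(V_n,W)/c$ satisfies (i), after a further enlargement of $N$. For general $m$, \eqref{e:pow} equals $E(n)^{m-1}\varepsilon_n^{m-1}S(V_n,W)$. So (ii) follows from Lemma \ref{l:per}(ii).
\end{proof}

\subsection{A uniform bound on denominators}
\begin{prop}\label{p:den}
There are positive integers $D$ and $a$, depending only on $(G,F)$, with the following property. Let $m,n\ge1$, and let $V\in\cI_n^1$ and $W\in\cI_m^n$ have finite structures. Then $D\,S(V,W)$ is an algebraic integer, and $S(V,W)=0$ unless $W$ is fixed by $F^a$.
\end{prop}
\begin{proof}
Place $V=V_n$ in a family. Fix $k\geq1$ and let $n'$ run through $n(1+kmN\Z_{\ge0})$, so that $\cI_{km}^{n'}=\cI_{km}^n$. By \eqref{e:lef},
\[
(T_W^{n'})^{*k}=\sum_{W'\in\cI_{km}^n}c_{W'}(n')\,T_{W'}^{n'}
\]
with Lefschetz functions $c_{W'}$. Pairing with $\chi^{km}_{V_{n'}}$ gives
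\[
E(n')^{k-1}\bigl(\varepsilon_{n'}^{m-1}S(W,V_{n'})\bigr)^k=\sum_{W'}c_{W'}(n')\,\varepsilon_{n'}^{km-1}S(W',V_{n'}).
\]
By Lemma \ref{l:fam} this is an identity of exponential polynomials. Expand it at $n$. By Lemma \ref{l:arith}, the coefficients on the right become integral after multiplication by $f_V$.

For a nonarchimedean absolute value $|\cdot|_v$ on $\Qb$, let $\|\cdot\|_v$ be the maximum of the absolute values of the coefficients on $\Qb[\Lambda]$. It is multiplicative by Gauss's lemma. Therefore
\[
\|E\|_v^{k-1}\,|S(W,V)|_v^k\le|f_V|_v^{-1}\qquad\text{for all }k.
\]
Letting $k\to\infty$ gives $\|E\|_v|S(W,V)|_v\le1$. So $c\,S(W,V)$ is integral for every coefficient $c$ of $E$. As there are finitely many families, this gives $D$.

Now fix $m$ and $n$. The pairs $(V,W)\in\cI_n^1\times\cI_m^n$ with $S(V,W)\ne0$ form a Galois-stable set, on which $\sum|S(V,W)|^2=r$. By the inequality of arithmetic and geometric means, the average of $|S|^2$ on each Galois orbit is at least $D^{-2}$. So there are at most $rD^2$ such pairs. Since $F$ fixes $\chi_V^m$, it permutes the $W$ that are paired with a given $V$. We may take $a=(rD^2)!$.
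\end{proof}

\subsection{Proof of Theorem \ref{t:A}}
(i) By Lemma \ref{l:fin}, the ratios $\lambda$ between proportional Shintani descents form a finite set modulo roots of unity. All conjugates of such a $\lambda$ have absolute value $1$. So if $\lambda$ is not a root of unity, it is not integral. Choose $m\geq1$ such that $D^2\lambda^m$ is nonintegral for every ratio that is not a root of unity.

Let $m_0$ be a common multiple of $N$, of $m$, and of the periods in Lemma \ref{l:fam}(ii) for all families and all $W\in\cI_m^d$ with $d\mid m$. Let $V_n$ and $V_{n'}$ lie in one family, with $n\equiv n'\pmod{m_0}$. Give both finite structures, and write $\Sh_{n'}(V_{n'})=\lambda\Sh_n(V_n)$. Then $S(V_{n'},W)=\pm\lambda^mS(V_n,W)$ for all $W\in\cI_m^n$, with a common sign. Hence
\[
\pm\lambda^m=\sum_WS(V_{n'},W)\overline{S(V_n,W)}.
\]
By Proposition \ref{p:den}, $D^2\lambda^m$ is integral. So $\lambda$ is a root of unity.

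(ii) Choose $e$ divisible by the exponents of all pure inner forms of $G^F$, and such that the finitely many lines of Shintani descents are defined over $\mathbb Q(\mu_e)$. Let $e\mid m$ and $v=\Sh_m(W)$. We normalize $W=(x,W)$ so that $x$ acts trivially. Let $M$ be the order of the image of the extended representation. Choose $t\equiv-1\pmod e$ divisible by every prime that divides $M$ but not $m$. Then $j=1+mt$ is prime to $Mm$.

Let $\sigma$ raise the $Mm$-th roots of unity to the power $j$. If $x=gy^m$ with $g\in G^y$, then $y^j=yg^{-t}x^t$ acts on $W$ as $gy$ does. Also $g(gy)^m=x$. Hence $\sigma v(g,y)=v(g,gy)$, that is, $\sigma v=\Theta v$. Since $j\equiv1\pmod e$, the automorphism $\sigma$ preserves the line of $v$. \qed

\section{Products of almost characters}\label{s:prod}
From now on we give families finite structures. This is possible by Theorem \ref{t:A}(i), after enlarging $N$. A sequence of positive integers $m_j$ is \emph{null} if every positive integer divides almost all of its terms.

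\begin{defn}
A \emph{tower} is a sequence $A=(A^n)_{n\ge1}$, with $A^n\in\cF_{0,n}$, of the following form. There are a null sequence $m_j$ and elements $W_j\in\cI^1_{m_j}$ with finite structures such that, for each $n$, we have $A^n=s(T^n_{W_j})$ for almost all $j$.
\end{defn}

Let $(W_m)$ be a family indexed by the multiples of $N$. Apply Lemma \ref{l:fam}(ii) to the coordinates of $s(T^n_{W_m})$. It shows that, for each $n$, the function $\varepsilon_m^{n-1}s(T^n_{W_m})$ is independent of $m$ when $m$ is sufficiently divisible. This has the following consequences.
\begin{enumerate}
\item[(T1)] Any sequence $W_j\in\cI^1_{m_j}$ with $m_j$ null defines a tower, after we pass to a subsequence and choose suitable finite structures.
\item[(T2)] For each tower $A$ there are a family $(W_m)$ and signs $\eta_m$ such that, for each $n$, we have $A^n=\eta_m^{n-1}s(T^n_{W_m})$ for all sufficiently divisible $m$.
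\item[(T3)] Each $A^n$ is an almost character of $(G,F^n)$. There are towers $A_1,\dots,A_r$ such that, for every $n$, the $A_i^n$ are orthonormal and represent exactly the $F$-stable lines of almost characters of $(G,F^n)$.
\end{enumerate}
For (T3), note that the lines of almost characters of $(G,F^n)$ are indexed $F$-equivariantly by $\cI_m^n$ when $m$ is sufficiently divisible. Note also that the terms $A^n$ with $e\mid n$ form a tower for $F^e$.

\begin{prop}\label{p:prod}
Let $A_1,A_2,A_3$ be any towers. Each of the sequences $A_1^n*(A_2^n)^\vee$ and $A_1^n*A_2^n*(A_3^n)^\vee$ is the sequence of trace functions of a class in $K(G,F)$.
\end{prop}
\begin{proof}
Take $W_{i,m}$ and $\eta_{i,m}$ as in (T2). The class $w_{i,m}=\eta_{i,m}[W_{i,m}\otimes\eta_{i,m}]$ has trace functions $\eta_{i,m}^{n-1}T^n_{W_{i,m}}$. Define $w_{i,m}^\vee$ in the same way from $W_{i,m}^\vee$. In the two cases put
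\[
K_m=w_{1,m}*w_{2,m}^\vee\quad(k=2),\qquad K_m=w_{1,m}*w_{2,m}*w_{3,2m}^\vee\quad(k=3).
\]
These are classes on $G$. For each fixed $n$, the function $T^n_{K_m}$ is the desired product once $m$ is sufficiently divisible. It suffices to show that $T^n_{K_m}$ stabilizes for all $n$ at once. We assume that $a\mid m$.

By \eqref{e:exp} and \eqref{e:schur},
\[
T^n_{K_m}=\sum_{V\in\cI_n}\kappa_m(V)f_V^{-1}\chi_V^0,
\]
where $\kappa_m(V)/f_V^k$ is zero or, up to sign, a product of $k$ entries of $S$ and their conjugates. By Proposition \ref{p:den}, $\kappa_m(V)=0$ unless $V$ is fixed by $F^a$, and hence by $F^d$ with $d=\gcd(a,n)$. All such $V$ lie in finitely many families for the Frobenius maps $F^d$ with $d\mid a$.

Fix one of these families $(V_n)$, with indices $n=n_0+N'i$ for $i\ge0$, and with exponential polynomial $E$. Put $u_m(i)=\kappa_m(V_n)/E(n)^k$. By Lemma \ref{l:fam}, $u_m$ takes finitely many values, and by Lemma \ref{l:arith} their conjugates have absolute value at most $1$. Write $\chi^d_{V_n}=\sum_{U\in\cI_d}v_UT_U^n$, where the $v_U$ depend on neither $m$ nor $n$. Then
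\begin{equation}\label{e:kappa}
E(n)^ku_m(i)=\la T^n_{K_m}*\chi^d_{V_n},\chi^d_{V_n}\ra=\sum_{U,U'}v_U\bar v_{U'}\la T^n_{K_m}*T_U^n,T_{U'}^n\ra .
\end{equation}
The inner products on the right are Lefschetz functions. So $u_m$ is periodic by Lemma \ref{l:per}(ii), and we may write $u_m(i)=\sum_\zeta c_\zeta\zeta^i$, summing over roots of unity.

Fix $\gamma\in\Lambda$ occurring in $E^k$ and compare the coefficients of $\zeta^i\gamma^n$ in \eqref{e:kappa}. We obtain an integer $D'$, independent of $m$, such that all $D'c_\zeta$ are integral. Parseval's identity gives $\sum_\zeta|\sigma c_\zeta|^2\le1$ for every Galois automorphism $\sigma$. Averaging over $\sigma$ shows that at most $D'^2$ of the $c_\zeta$ are nonzero.

Consequently $u_m-u_{m'}$ is a sum of at most $2D'^2$ exponentials. It vanishes identically if it vanishes for $0\le i<2D'^2$, and this holds when $m$ and $m'$ are sufficiently divisible. Since there are finitely many families, we are done.
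\end{proof}

\section{Values of almost characters at the identity}\label{s:one}
Our goal in this section is the following result. Representations of $\Pi$ are always finite dimensional.

\begin{prop}\label{p:one}
For every tower $A$ there is a virtual representation $M$ of $\Pi$ such that $A^n(1,y)=\tr(y^{-1},M)$ for all $n\ge1$ and $y\in GF^n$.
\end{prop}

Given a null sequence $m_j$, write $G_j=G^{F^{m_j}}$, and similarly for other groups. Put $\Gamma_j=G_j\rtimes\la F\ra$. Every element of $\tG$ lies in almost all $\Gamma_j$. A \emph{system} is a sequence of representations $W_j$ of $\Gamma_j$ with finite image that are irreducible on $G_j$.

A sequence of representations $W_j$ of $\Gamma_j$ is \emph{good} if, after we pass to a subsequence, there are virtual representations $M_j$ of $\Pi$ of bounded total dimension such that, for each $y$ of positive degree,
\[
\tr(y^{-1},W_j)=\tr(y^{-1},M_j)\quad\text{for almost all }j.
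\]
We will show that every system is good. Rescaling the action of $F$ does not affect goodness. So by (T1) we may assume that a system defines a tower $A$. In that case $A^n(1,y)=\tr(y^{-1},W_j)$ for almost all $j$. We also use the following reduction.

\begin{enumerate}
\item[(R)] Let $G'\to G$ commute with Frobenius and be surjective on component groups. If the pullback of $(W_j)$ to $G'$ is good, then so is $(W_j)$.
\end{enumerate}
Indeed, by Lang's theorem, two elements of positive degree with the same image in $\Pi$ are conjugate in almost all $\Gamma_j$. So we may take the invariants of $M_j$ under the finite kernel of $\Pi'\to\Pi$.

\subsection{The reductive case}
\begin{lem}\label{l:red}
If $G^\circ$ is reductive, every system is good.
\end{lem}
\begin{proof}
Let $T\subset B=TU$ be an $F$-stable maximal torus and Borel subgroup of $G^\circ$, with Weyl group $\bW$. Put $\cN=N_{\tG}(T)$. Then $\cN/T=\bW\rtimes\Pi$, and we extend the length function $l$ by $l(wy)=l(w)$. We write $m=m_j$.

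Let $e$ be the averaging idempotent of $U_j$ and put $J_j=eW_j$. Harish-Chandra theory gives $\dim J_j\le d:=|\pi_0||\bW|$. The characters of $T_j$ on $J_j$ are permuted by $F$, so they are fixed by $F^{d!}$. Their orders therefore divide $b=|T^{F^{d!}}|$. Each $t\in T$ is a $b$-th power in almost all $T_j$, so it acts trivially on almost all $J_j$.

For $\nu\in\cN$ let $\rho_j(\nu)$ be the operator $e\nu e$ on $J_j$. We have $\rho_j(\nu)\rho_j(\nu')=\rho_j(\nu\nu')$ when lengths add. For a simple reflection with coroot $\alpha^\vee$ and standard lift $\dot s$, the Bruhat decomposition of $SL_2$ gives
\[
\rho_j(\dot s)\rho_j(\dot s^{-1})=q^{-m}\Bigl(1+\sum_{t\in\mathbb F_{q^m}^\times}\rho_j(\alpha^\vee(t)\dot s)\Bigr).
\]
Choose $\Gamma_j$-stable $\overline\Z_\ell$-lattices in the $W_j$; they are preserved by $e$. We have $q^m\to1$ $\ell$-adically. The sum over $t$ is divisible by $(q^m-1)/\gcd(b,q^m-1)$, so it tends to $0$.

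Consider the ring of sequences in $\overline\Z_\ell$ modulo those tending to $0$ along a nonprincipal ultrafilter. It is a domain, and the relations above show that the $\rho_j$ define a representation $\rho$ of $\cN/T$ over it.

We compute the traces of $\rho$. Let $y$ have degree $n>0$ and normalize $B$ and $T$. For $\nu=\dot wy$ consider the Deligne--Lusztig variety
\[
Y_\nu=\{hU\in G^\circ/U:\ h^{-1}yh\in U\nu U\}.
\]
For almost all $j$ we have $y^{m/n}=F^m$. Given $g\in G^{\circ y}$, an element of $G^\circ$ conjugates $(gF^m,y)$ to a pair $(F^m,y')$ with $y'\in G^\circ_jy$. This gives a bijection on conjugacy classes which preserves the orders of centralizers. We have $A^n(g,y)=\tr(y'^{-1},W_j)$. The fixed points of $gF^m$ on $Y_\nu$ correspond to the $hU_j\in G_j^\circ/U_j$ with $h^{-1}y'h\in U\nu U$. Hence
\[
\frac1{|G^{\circ y}|}\sum_{g\in G^{\circ y}}A^n(g,y)\,|Y_\nu^{gF^m}|=\frac1{|U_j|}\sum_{z\in U_j\nu U_j}\tr(z^{-1},W_j)=q^{ml(w)}\tr\rho_j(\nu^{-1}).
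\]
The operators $F^m$ on $H_c^*(Y_\nu)$ tend $\ell$-adically to the identity. Passing to the limit gives
\[
\tr\rho(\nu^{-1})=\la A^n(\cdot,y),H_c^*(Y_\nu)\ra_{G^{\circ y}}.
\]
These numbers are algebraic. By the Nullstellensatz they are the traces $\tr(\nu^{-1},J)$ for a representation $J$ of $\cN/T$ over $\Ql$.

By \cite[7.1, 7.5]{DL}, the regular character of $G^{\circ y}$ is $|\bW|^{-1}\sum_wd_wH_c^*(Y_{\dot wy})$, where
\[
d_w=\sgn(w)\,q^{-n\dim U}\,|(G^\circ/T)^{\dot wy}|.
\]
Pairing it with $A^n(\cdot,y)$ shows that $A^n(1,y)$ is the trace of $y^{-1}$ on the virtual representation
\[
\bigl(J\otimes\sgn\otimes H_c^*(G^\circ/T)(\dim U)\bigr)^{\bW}.\qedhere
\]
\end{proof}

\subsection{The Heisenberg case}
We recall Serre duality from \cite[\S7 and Appendix A]{Bo} and \cite[\S3]{BD}. For a connected unipotent group $H$, the multiplicative local systems on $H$ form a commutative perfect algebraic group $H^*$. Algebraic actions on $H$ induce algebraic actions on $H^*$. A point $\cL\in H^*$ fixed by a Frobenius $y$ gives a character $\chi_\cL$ of $H^y$. If $H$ is commutative, then $H^*$ is connected of dimension $\dim H$, and $(H^*)^y$ is the character group of $H^y$.

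Let $H\subset H'$ be connected unipotent groups with $[H',H']\subset H$. The kernel of $H'^*\to H^*$ is $(H'/H)^*$. An invariant $\cL\in H^*$ extends to $H'$ if its pullback under the commutator map of $H'$ is trivial.

Now let $G$ be affine, with unipotent radical $R$. Let $H\subset R$ be a connected subgroup normal in $\tG$, and let $\cL\in H^*$ be fixed by $\tG$. Let $Z/H$ be the connected centre of $R/H$. The pullback of $\cL$ by the commutator map defines a homomorphism
\[
\phi:R/H\to(Z/H)^*,
\]
which on rational points is the pairing $\chi_\cL([r,z])$. A system \emph{lies over $\cL$} if $H_j$ acts on $W_j$ by $\chi_\cL$.

\begin{lem}\label{l:heis}
If $Z=R$ and $\phi$ has finite kernel, every system lying over $\cL$ is good.
\end{lem}
\begin{proof}
Write $\ker\phi=K/H$ and fix representatives $z_i\in K$ of this finite $p$-group. We discard finitely many $j$ whenever convenient. The irreducible representations $\pi$ of $R_j$ over $\chi_\cL$ correspond to the extensions $\omega$ of $\chi_\cL$ to $K_j$, and
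\begin{equation}\label{e:end}
\End(\pi)=\bigoplus_{r\in R_j/K_j}\Ql\,\pi(r).
\end{equation}
Call $\omega$ \emph{special} if $\omega(z_i)=1$ for all $i$. There is at most one special $\omega$ for each $j$. Each element of $H$ lies in the kernel of $\chi_\cL$ for almost all $j$. So each element of $K$ lies in the kernel of the special character for almost all $j$.

Let $\deg y>0$. By Lang's theorem, $yz_i$ is conjugate to $y$ under almost all $R_j$. So $y^{-1}$ has trace zero on every $y$-stable isotypic part with nonspecial $\omega$. If no special character occurs in $W_j$ for infinitely many $j$, we can take $M_j=0$. We therefore assume that $W_j$ contains the special representation $\pi_j$.

\emph{Extending $\pi_j$.} Put $L_j=(G^\circ/R)_j$. Once this reductive group is split and $q^{m_j}>9$, the groups $H^1(L_j,\Ql^\times)$ and $H^2(L_j,\Ql^\times)$ have order prime to $p$. Indeed, the simply connected cover of the derived group then has a perfect group of rational points with trivial Schur multiplier \cite{St}. The map from that group to $L_j$ has kernel and cokernel of order prime to $p$.

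The group $G^\circ$ acts trivially on $K/H$. So $g\mapsto{}^g\omega/\omega$ is a homomorphism from $L_j$ to a $p$-group, and it must be trivial. Also, $F$ and fixed representatives of $\pi_0$ preserve the special character for almost all $j$. Hence $\pi_j$ is stable under $\Gamma_j$.

The degree of $\pi_j$ and the order of its determinant are powers of $p$. So the obstruction to extending $\pi_j$ to $G_j^\circ$ vanishes, and there is a unique extension $\tilde\pi_j$ whose determinant has $p$-power order. It is stable under $\Gamma_j$.

The obstruction to extending $\tilde\pi_j$ to $\Gamma_j$ lies in the finite group $H^2(\Pi,\Ql^\times)$, so it is constant on a subsequence. It is killed by a central extension of $\Pi$ by a finite cyclic group. We pull $\tG$ back to this extension, as (R) permits. Then $\tilde\pi_j$ extends to $\Gamma_j$ with finite image, and $W_j=\tilde\pi_j\otimes W_j'$, where $(W'_j)$ is a system for $G/R$. By Lemma \ref{l:red}, it remains to prove that $(\tilde\pi_j)$ is good.

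\emph{The traces of $\tilde\pi_j$.} By (R) we may replace $G$ by $R\cdot G^{F^c}$ for a suitable $c$. Thus $G^\circ=R$. Let $A$ be the tower of $(\tilde\pi_j)$. Fix $y$ of degree $n>0$ and put $\alpha=A^n(1,y)$.

The number $|\alpha|^2$ is the trace of $y$ on \eqref{e:end}. For almost all $j$, the $y$-stable summands correspond to $(R/K)^y$ and have representatives $r$ independent of $j$. On each of them $y$ acts by $\omega(r^{-1}yry^{-1})=1$. Hence
\[
|\alpha|^2=|(R/K)^y|=|R^y|/|H^y|.
\]
The function $A^n(\cdot,y)$ is supported on $R^y$, and it has mean square $1$ there, being a Shintani descent for $R$.

For $h\in H^y$, an element of $H$ conjugates $(hF^{m_j},y)$ to $(F^{m_j},h'y)$ with $h'\in H_j$. Then $A^n(h,y)=\chi_\cL(h')^{-1}\alpha$. Computing the commutator of lifts of these two pairs in the central extension of $H$ that defines $\cL$, we find $\chi_\cL(h')=\chi_\cL(h)^{\pm1}$, with a sign independent of $h$. So on $H^y$ the function $A^n(\cdot,y)$ is $\alpha$ times a character. This accounts for its whole norm, so it vanishes outside $H^y$. Therefore
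\[
\bigl(A^n*A^n*(A^n)^\vee\bigr)(1,y)=\alpha\,|\alpha|^2|H^y|^2=q^{n(\dim R+\dim H)}A^n(1,y).
\]
By Proposition \ref{p:prod}, the left side is the trace of $y^{-1}$ on the stalk at $1$ of a class in $K(G,F)$. That stalk is a virtual representation of $\Pi$.
\end{proof}

\subsection{The general case}
\begin{lem}\label{l:good}
For every algebraic group $G$, every system is good.
\end{lem}
\begin{proof}
First let $G$ be affine. We treat systems lying over a pair $(H,\cL)$ as above, by induction on $\dim G-\dim H$. The case $H=1$ is the assertion. Let $H'/H$ be the neutral component of $\ker\phi\cap(Z/H)$. The group $H'$ is normal in $\tG$.

Suppose that $H'=H$. Then $\phi$ maps $Z/H$ onto $(Z/H)^*$, so $R/H=(Z/H)\cdot(\ker\phi)^\circ$. The connected centre of $(\ker\phi)^\circ$ is thus central in $R/H$. It lies in $H'/H$, so it is trivial. A nontrivial connected unipotent group has a centre of positive dimension, so $(\ker\phi)^\circ=1$. Hence $Z=R$, and Lemma \ref{l:heis} applies.

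Suppose that $H'\ne H$. The extensions of $\cL$ to $H'$ form a coset $Y\subset H'^*$ of $(H'/H)^*$. The points of $Y$ fixed by $F^{m_j}$ correspond to the extensions of $\chi_\cL$ to $H'_j$. Those occurring in $W_j$ form an $F$-stable $G_j$-orbit $\Omega_j$, so each is fixed by an element of degree $1$. There are finitely many conjugacy classes of elements of degree $1$, and each such element fixes finitely many points of $Y$. On a subsequence, the $\Omega_j$ therefore lie in a single $G$-orbit $O$.

Fix $\cL'\in O$. Its stabilizer in $\tG$ has the form $G'\rtimes\la F'\ra$ with $\deg F'=1$, and $F'^{m_j}=F^{m_j}$ for almost all $j$. For $y$ of positive degree, the finite set $O^y$ lies in $G_j\cL'$ for almost all $j$. So if $\cL'\notin\Omega_j$ for infinitely many $j$, we can take $M_j=0$.

Otherwise $W_j$ is induced from its $\cL'$-isotypic part. These parts form a system for $(G',F')$ lying over $(H',\cL')$. By induction that system is good, say with virtual representations $M_j'$. They define equivariant virtual local systems $\mathcal M_j'$ on $O$. The formula for induced characters and the trace formula give
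\[
\tr(y^{-1},W_j)=\sum_{o\in O^y}\tr(y^{-1},(\mathcal M'_j)_o)=\tr(y^{-1},H_c^*(O,\mathcal M'_j))
\]
for almost all $j$. These cohomology groups have bounded dimension, since the monodromy factors through $\pi_0(G')$. This settles the affine case.

For general $G$, let $G_{\rm aff}$ be the largest connected affine subgroup and let $Z_0$ be the connected centre of $G^\circ$. Then $G^\circ=G_{\rm aff}Z_0$ by Rosenlicht's theorem. By Lang's theorem, $(G_{\rm aff})_j(Z_0)_j$ has bounded index in $G_j$. So $W_j$ has bounded length on $(G_{\rm aff})_j$.

Choose $c$ such that the affine group $G'=G_{\rm aff}G^{F^c}$ meets every component of $G$. On a subsequence, the restriction of $W_j$ to $G'_j\rtimes\la F\ra$ is a sum of a fixed number of terms, each induced from a system for $(G',F^e)$ with a fixed $e$. It is therefore good, and (R) finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:one}]
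Let $A$ be defined by $(x_j,W_j)$. If $x_j$ is not conjugate to $F^{m_j}$ for infinitely many $j$, then $A^n(1,y)=0$ for all $y$. Otherwise Lemma \ref{l:good} gives virtual representations $M_j$ with $\tr(y^{-1},M_j)=A^n(1,y)$ for each $y$ and almost all $j$.

Choose $c\geq1$ with $F^c$ central in $\Pi$. For each of the finitely many $y\in\Pi$ of degree between $1$ and $c$, the function $i\mapsto\tr((yF^{ci})^{-1},M_j)$ is a sum of boundedly many exponentials. It is thus determined by boundedly many initial values. So we may take $M=M_j$ for large $j$.
\end{proof}

\section{Completion of the proof}\label{s:end}

\subsection{Towers come from virtual complexes}
\begin{prop}\label{p:class}
For every tower $A$ there is a class $C\in K(G,F)$ with $T_C^n=A^n$ for all $n$.
\end{prop}
\begin{proof}
Let $\delta\in\cF_{0,n}$ be the characteristic function of the pairs $(1,y)$. It is the unit for convolution, and $\delta^\vee=\delta$. Expanding it in an orthonormal basis $\{B\}$ of almost characters of $(G,F^n)$ gives
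\begin{equation}\label{e:unit}
A^n=\sum_B\la B,\delta\ra\;A^n*B^\vee .
\end{equation}
Each term depends only on the line of $B$.

\emph{Finitely many towers contribute.} For sufficiently divisible $m$ we have $A^n=\pm s(T_W^n)$ and $B=s(T^n_{W'})$, with $W\in\cI_m^1$ and $W'\in\cI_m^n$. If $A^n*B^\vee\ne0$, there is a $V\in\cI_n$ with $S(W,V)\ne0$ and $S(V,W')\ne0$. By Proposition \ref{p:den}, $V$ is fixed by $F^d$, where $d=\gcd(a,n)$. By the same proposition for $F^d$, the element $W'$ is fixed by $F^{a'}$, where $a'$ is independent of $n$. So the $F$-orbit of the line of $B$ has size dividing $\gcd(a',n)$.

For each $e\mid a'$, choose towers $(B^n)_{e\mid n}$ for $F^e$ that represent the $F$-orbits of size $e$ of lines of almost characters of $(G,F^e)$. By (T3) for $F^e$, the right side of \eqref{e:unit} is a sum, over these finitely many towers, of the functions
\begin{equation}\label{e:orb}
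\sum_{i=0}^{e-1}F^i\bigl(\la B^n,\delta\ra\,A^n*(B^n)^\vee\bigr).
\end{equation}
Here \eqref{e:orb} is understood to be zero if $e\nmid n$.

\emph{Clearing denominators.} The Hopf algebra $H^*(G^\circ)$ is the exterior algebra on its primitive part $H_{\rm pr}$, which lies in odd degrees. So
\[
|G^{\circ y}|=q^{n\dim G}\det(1-y\mid H_{\rm pr})\qquad(\deg y=n).
\]
Choose $c\geq1$ such that $y^c=F^{c\deg y}$ in $\Pi$ for all $y$, and put
\[
Q(n)=\det(1-F^{cn}\mid H_{\rm pr})=\prod_i(1-\beta_i^n).
\]
Then $|\beta_i|<1$. The function
\[
Q(n)/|G^{\circ y}|=q^{-n\dim G}\det(1+y+\dots+y^{c-1}\mid H_{\rm pr})
\]
is a virtual character of $\Pi$. By Proposition \ref{p:one} for $F^e$,
\[
Q(n)\la B^n,\delta\ra=\frac1{|\pi_0|}\sum_{y\in\Pi,\ \deg y=n}\frac{Q(n)}{|G^{\circ y}|}B^n(1,y)
\]
is the trace of Frobenius on the $\pi_0$-invariants of a virtual representation. It is therefore a Lefschetz function.

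By Proposition \ref{p:prod} for $F^e$, the product of $Q(n)$ with \eqref{e:orb} is the trace function of a class induced from $K(G,F^e)$. Summing, we obtain $C'\in K(G,F)$ with
\begin{equation}\label{e:Q}
T^n_{C'}=Q(n)A^n\quad\text{for all }n.
\end{equation}

\emph{Dividing by $Q$.} Fix a commuting pair $(g,y)$ of degrees $(0,d)$. The numbers $A^{di}(g,y^i)$ are algebraic integers. By \eqref{e:Q} they are quotients of two Lefschetz functions of $i$, so they lie in a finitely generated field, hence in the ring of integers of a number field.

The Hadamard quotient theorem \cite{vdP} says that, in characteristic zero, a quotient of linear recurrence sequences whose terms lie in a finitely generated ring is a linear recurrence sequence. Since $Q(di)$ is not a zero divisor among such sequences, \eqref{e:Q} shows that no polynomial coefficients occur. So $i\mapsto A^{di}(g,y^i)$ is a finite linear combination of exponentials.

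Write $Q(n)=(1-\beta^n)Q_1(n)$ with $|\beta|=q^{-w/2}$. The class $C'$ is an integral combination of pointwise pure equivariant local systems on invariant locally closed subsets. Shifting weights by powers of $\beta$, we can write
\[
C'=C''-C''\otimes\beta+C''',
\]
where all pointwise weights in $C'''$ lie in $[0,w)$. The function $i\mapsto T^{di}_{C'''}(g,y^i)$ is $1-\beta^{di}$ times a linear combination of exponentials. If it were nonzero, two of its bases would have absolute values in a ratio of at least $|\beta|^{-d}$. The bound on weights forbids this. So $T^n_{C'''}=0$ and $T^n_{C''}=Q_1(n)A^n$ for all $n$. Removing the factors of $Q$ one at a time gives $C$.
\end{proof}

\subsection{Proof of Theorem \ref{t:B}}
By Lemma \ref{l:lead}(iii), every Shintani class has a leading term. We define $CS(G)$ to be the set of leading terms of Shintani classes, for all Frobenius maps of $G$.

Let $C,C'$ be Shintani classes for one Frobenius, with leading terms $P,P'$. The number $|\la T_C^n,T_{C'}^n\ra|$ is $0$ or $1$. By Lemma \ref{l:lead}(i) it tends to $1$ if $P\cong P'$ geometrically, and to $0$ otherwise. Thus $P\cong P'$ if and only if the two trace functions are proportional for infinitely many $n$, and then they are proportional for all large $n$.

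Apply Proposition \ref{p:class} to the towers $A_1,\dots,A_r$ of (T3). After changing signs, we get Shintani classes $C_i=[P_i]+(\text{terms of lower weight})$. The $P_i$ are distinct and $F$-stable, and the $T^1_{C_i}$ represent all almost characters of $(G,F)$.

Conversely, let $P\in CS(G)^F$. Any two Frobenius maps of $G$ have a common power, so $P$ is the leading term of a Shintani class $C$ for some $F^d$. The Shintani class $F(C)$ has the same leading term. Hence the line of the $F^n$-trace function of $C$ is $F$-stable for all large multiples $n$ of $d$. By (T3), some $A_i^n$ spans this line for infinitely many $n$, and so $P\cong P_i$. This proves everything except uniqueness.

Suppose that $C$ and $C'$ are Shintani classes with top weight parts $[P\otimes\lambda]$ and $[P]$. For large $n$ we have $T_C^n=u_nT_{C'}^n$, where $u_n$ is a root of unity and $u_n=\la T_C^n,T_{C'}^n\ra=\lambda^n+o(1)$. By the trace formula, as in Lemma \ref{l:lead}(i), all the $u_n$ lie in one finitely generated field. So they take finitely many values. It follows that $\lambda$ is a root of unity and that $u_n=\lambda^n$ for large $n$. Lemma \ref{l:lead}(ii) gives $C=C'\otimes\lambda$. \qed

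\subsection{Proof of Theorem \ref{t:C}}
Let $G$ be connected reductive, with an $F$-stable Borel subgroup $B=TU$ and maximal torus $T$. We first show that the geometric perverse constituents of $K=W*W'^\vee$, for $W,W'\in\cI_m$, are character sheaves. We follow the method of \cite{MV}.

Call a complex \emph{monodromic} if it lies in the triangulated category generated by complexes that are equivariant for right translation by $T$ through some isogeny $t\mapsto t^c$. Convolution on the left preserves this property. Let $\mathbf 1_U$ be the constant sheaf on $U$.

The complex $W'^\vee*\mathbf 1_U$ is equivariant under conjugation by $B$ and under translation by $U$ on both sides. On a Bruhat cell its cohomology sheaves are therefore pulled back from $T\dot wF^{-m}$. Conjugation by $T$ is transitive on this coset, with finite stabilizers of order prime to $p$. So these sheaves are sums of Kummer local systems, and $W'^\vee*\mathbf 1_U$ is monodromic.

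It follows that $K*\mathbf 1_U$ is monodromic. Hence it is an iterated extension of shifts of $B$-equivariant Kummer local systems on Bruhat cells. Averaging such a local system from $B$ to $G$ gives one of Lusztig's complexes $K_w^\cL$, whose perverse constituents are character sheaves by definition. Averaging $K*\mathbf 1_U$ gives the convolution of $K$ with the Springer sheaf, which has a shift of $K$ as a direct summand. This proves the claim.

By the proofs of Propositions \ref{p:prod} and \ref{p:class}, the class $C'$ in \eqref{e:Q} therefore involves only character sheaves. By Lemma \ref{l:lead}(ii) it is obtained from $C$ by applying the operators $X\mapsto X-X\otimes\beta_i$. These operators are injective on the summand of $K(G,F)$ attached to each $F$-orbit of geometrically simple sheaves. So $C$ also involves only character sheaves.

We now use Lusztig's theorem that the characteristic functions of the $F^n$-stable character sheaves, normalized to have weight $\dim G$, form an orthonormal basis of $\Fun([G],F^n)$. This is \cite[V, 25.2, 25.7]{L1}, and it holds for all $p$ by \cite{L2}; see \cite[\S2.4]{Ge}. It shows that Lemma \ref{l:lead}(i) has no error term for character sheaves.

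Write $C=\sum_wC_w$ according to weight. Then $\la T^n_{C_w},T^n_{C_{w'}}\ra$ is a Lefschetz function whose bases all have absolute value $q^{(w+w')/2-\dim G}$. For the least $w$ with $C_w\ne0$, the nonzero function $\|T^n_{C_w}\|^2$ cannot cancel against any other term of $\|T_C^n\|^2=1$. So this least weight is $\dim G$, and $C=\pm[P]$ for a character sheaf $P$.

Thus the trace functions of the $P\in CS(G)^F$ form a basis contained, up to scalars, in Lusztig's basis. Hence every $F$-stable character sheaf occurs. Since every character sheaf is stable under a power of $F$, the theorem follows. \qed

\end{document}
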